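\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=2.4cm,vmargin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\X}{\mathsf X}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Continuous entropy solutions to $2\times2$ systems]{H\"older regularity of continuous entropy solutions to $2\times2$ systems of balance laws and applications to uniqueness}
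\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuous solution of a strictly hyperbolic, genuinely nonlinear $2\times2$ system of balance laws in one space dimension is locally $\frac12$-H\"older, provided the source is bounded and the inequality for a single strictly convex entropy holds. No modulus of continuity is assumed. The exponent is optimal, the spatial increments are $o(|h|^{1/2})$ at almost every point, and without source the solution is locally Lipschitz. We deduce that, without source, continuous entropy solutions of the Cauchy problem are unique. For genuinely nonlinear systems this answers a question of Chen, Vasseur and Yu, who showed that uniqueness can fail if the entropy inequality is dropped.
\end{abstract}

\maketitle

\section{Introduction}

Genuine nonlinearity drives characteristics that carry different values towards each other, either forward or backward in time. One therefore expects that a solution which stays continuous cannot oscillate much. For a scalar balance law
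\begin{equation}\label{e:law}
\partial_tu+\partial_xf(u)=g,\qquad g\in L^\infty,
\end{equation}
this is well understood. Dafermos \cite{Daf06} observed that, when $f$ is convex, the net flux into a thin strip adjacent to a characteristic has a sign, so that continuous solutions are Lipschitz along characteristics; see \cite{ABC} for non-convex fluxes. Caravenna, Marconi and Pinamonti \cite{CMP} combined this estimate with the fact that characteristics carrying different values cannot meet. They obtained the optimal H\"older exponent, which is $\frac12$ if $f''>0$, and an improvement at almost every point. Scalar laws in several space dimensions are studied in \cite{ACCM}.

For systems the expectation is wrong. Chen, Vasseur and Yu \cite{CVY} constructed distinct continuous weak solutions with the same initial datum, and $g=0$, for a class of $2\times2$ systems which contains genuinely nonlinear ones. No condition imposed on shocks can select among such solutions. They asked \cite[\S~1.1]{CVY} whether uniqueness is restored by a convex entropy $\eta$, that is, by the inequality
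\begin{equation}\label{e:entropy}
\partial_t\eta(u)+\partial_xq(u)\le D\eta(u)\,g .
\end{equation}

The classical weak--strong principle \cite{Daf79,DiP} gives uniqueness under \eqref{e:entropy} when one of the solutions is Lipschitz. In \cite{GJK} this is relaxed to fractional regularity of order above $\frac12$ together with a one-sided bound. For data of small total variation we refer to \cite{BG,CKV}. Closest to our problem, Cheng, Faile and Krupa \cite{CFK} showed that for genuinely nonlinear systems the non-uniqueness of \cite{CVY} does not extend to $C^{0,\alpha}$ with $\alpha>\frac12$. The results based on kinetic formulations \cite{PT,AMT,Tal} need no regularity, but they require control of the production of \emph{all} entropies. That a single entropy may be insufficient is shown by the non-unique bounded entropy solutions recently constructed by Krupa \cite{Kr}.

In this paper we consider an arbitrary strictly hyperbolic and genuinely nonlinear $2\times2$ system \eqref{e:law}, and a solution $u$ which is merely continuous and satisfies \eqref{e:entropy} for one strictly convex entropy. We prove that the scalar picture is then recovered (Theorem~\ref{t:holder} and Proposition~\ref{p:fine}):
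\[
u\in C^{0,1/2}_{\rm loc},\qquad u(t,x+h)-u(t,x)=o\big(\sqrt{|h|}\big)\quad\text{at a.e. }(t,x),
\]
and $u$ is locally Lipschitz if $g=0$. The exponent $\frac12$ is optimal for every such system.

\medskip
Our main application is a positive answer to the question of \cite{CVY} for all genuinely nonlinear $2\times2$ systems (Theorem~\ref{t:unique}): \emph{if $g=0$, two continuous entropy solutions with values in a compact set of states and with the same initial datum coincide.} For isentropic gas dynamics away from vacuum, a continuous entropy solution is even unique among all bounded entropy solutions. We make no claim about fields that are not genuinely nonlinear, which are also allowed in \cite{CVY}, nor about uniqueness when $g\ne0$.

The scalar argument meets two obstacles. First, oscillations of one family contribute to the flux across the characteristics of the other family, at the same quadratic order as the term that has a sign. We use the entropy to cancel this contribution, and we overcompensate slightly so that the remainder has a sign too. Second, the remainder is still too large to let the width of a single strip go to zero. We therefore sum the strip estimate over all positions and all values of a Riemann invariant, with the extremal points of a primitive of the solution in the role of characteristics. The remainders can then be absorbed, and we find that the cubes of the increments at scale $h$ have integral $o(h)$. This is exactly what is needed to balance all other entropies, after which the non-crossing argument of \cite{CMP} can be carried out. For scalar laws, cubic bounds on increments were obtained by a different method in \cite{GP}, and extremal points of the primitive were used together with a single entropy in \cite{DOW}.

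\medskip
\textbf{Structure of the paper:}
In \S~\ref{S:prel} we fix the setting and introduce two families of entropies; the second one is constructed in \S~\ref{S:app}. The cubic estimate is the subject of \S~\ref{S:cubic}. We derive H\"older regularity in \S~\ref{S:holder} and its almost everywhere improvement in \S~\ref{S:fine}. Uniqueness is proved in \S~\ref{S:unique}.

\section{Preliminary results}\label{S:prel}

Throughout the paper $\U\subset\R^2$ is open and $f\in C^\infty(\U;\R^2)$. The matrix $Df$ has real eigenvalues $\lambda_1<\lambda_2$, and the derivative of $\lambda_i$ along the $i$-th eigenvector never vanishes. An \emph{entropy pair} is a pair of smooth functions $(A,B)$ with $DB=DA\,Df$. We fix one entropy pair $(\eta,q)$ on $\U$ with $D^2\eta$ positive definite.

\begin{definition}
Let $\Omega\subset\R^2$ be open and $g\in L^\infty(\Omega;\R^2)$. A distributional solution $u\in C^0(\Omega;\U)$ of \eqref{e:law} is \emph{admissible} if
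\[
\mu\doteq\partial_t\eta(u)+\partial_xq(u)
\]
is a locally finite signed measure. An \emph{$i$-characteristic} is a $C^1$ solution of $\dot\gamma(t)=\lambda_i(u(t,\gamma(t)))$.
\end{definition}

Since a distribution with a sign is a measure, \eqref{e:entropy} implies admissibility.

Near any state $u_0$ there are Riemann coordinates $u=U(w,z)$ with $U(0,0)=u_0$ and
\[
Df\,U_w=\lambda_1U_w,\qquad Df\,U_z=\lambda_2U_z,\qquad \partial_w\lambda_1>0,\qquad\partial_z\lambda_2>0 .
\]
We identify states with their coordinates, set $\Q_r=[-r,r]^2$, and write $z(t,x)$ for $z(u(t,x))$. Entropy pairs are characterized by
\begin{equation}\label{e:pair}
B_w=\lambda_1A_w,\qquad B_z=\lambda_2A_z,
\end{equation}
and the compatibility condition for these equations is
\begin{equation}\label{e:wave}
(\lambda_1-\lambda_2)A_{wz}=(\partial_w\lambda_2)A_z-(\partial_z\lambda_1)A_w .
\end{equation}
We will use the integrating factor of Lax \cite{Lax},
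\[
\vartheta(w,z)\doteq\exp\int_0^w\frac{\partial_w\lambda_2}{\lambda_1-\lambda_2}(s,z)\,ds .
\]
Outside \S~\ref{S:unique} the order of the eigenvalues plays no role. Hence every statement about $z$ and $\lambda_2$ has a counterpart for $w$ and $\lambda_1$.

The first family of entropies is classical; see \cite{PT} and \cite[\S~2]{Tal}.

\begin{lemma}\label{l:exact}
There are $r_0>0$ and entropy pairs $(\Theta^k,\Psi^k)$ on $\Q_{r_0}$, depending smoothly on $k\in[-r_0,r_0]$, such that $\frac12\le\Theta^k\le2$ and
\begin{equation}\label{e:j}
j^k\doteq\lambda_2\Theta^k-\Psi^k=\int_k^z\big(\Theta^k\,\partial_z\lambda_2\big)(w,s)\,ds .
\end{equation}
In particular $j^k/(z-k)$ lies between two positive constants.
\end{lemma}

\begin{proof}
Let $\Theta^k$ solve the linear Goursat problem for \eqref{e:wave} with data $\Theta^k(w,k)=\vartheta(w,k)$ and $\Theta^k(0,z)=1$. It is smooth in $(k,w,z)$, and close to $1$ for small $w$. By \eqref{e:pair} and the definition of $\vartheta$, the function $j^k$ is constant on $\{z=k\}$. We normalize the flux $\Psi^k$ so that this constant is zero. Finally, \eqref{e:pair} gives $\partial_zj^k=\Theta^k\partial_z\lambda_2$.
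\end{proof}

A priori nothing is known about the production of these entropies. The only pairs at our disposal are those in the five-dimensional space
\[
\E\doteq\operatorname{span}\big\{(1,0),\ (0,1),\ (u_1,f_1),\ (u_2,f_2),\ (\eta,q)\big\}.
\]
The next lemma, proved in \S~\ref{S:app}, finds in $\E$ a density $R$ and a quantity $A\approx z-k$. In the frame moving with $R$, the flux of $A$ resembles the flux $(z-k)^2/2$ of Burgers' equation.

\begin{lemma}\label{l:adapted}
There are $c,C,\delta_0>0$ with the following property. For every $\delta\in(0,\delta_0)$ and every sufficiently small $r\in(0,\delta]$ there are pairs $(A,B)(\cdot\,;v)$ and $(R,S)(\cdot\,;v)$ in $\E$, whose coefficients are smooth functions of $v=(\xi,k)\in\Q_r$ with $C^1$ norm at most $C$, such that for all $u=(w,z)\in\Q_r$
\begin{gather}
\tfrac12\le R\le2,\qquad -2\le\partial_kA\le-\tfrac12,\qquad |A(u;(\xi,z))|\le C|w-\xi|^2,\label{e:a}\\
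|\partial_\xi R|+|\partial_\xi S|\le C|u-v|,\qquad|\partial_\xi A|\le C\delta|u-v|,\label{e:b}\\
c(z-k)^2-C\delta(w-\xi)^2\le F\le CA^2,\qquad\text{where }F\doteq B-\frac SR\,A .\label{e:c}
\end{gather}
\end{lemma}

We also need Nagumo's invariance theorem in its formulation with exterior balls; see \cite[Chapter~4, \S~2]{CLSW}. The local version below follows by multiplying the field by a cut-off function.

\begin{proposition}\label{p:nagumo}
Let $X$ be a continuous vector field on an open set $O\subset\R^2$ and let $\Sigma\subset O$ be relatively closed. Assume that $X(p)\cdot(m-p)\le0$ whenever a closed ball in $O$ with centre $m$ meets $\Sigma$ only at a point $p$ of its boundary. Then from every point of $\Sigma$ starts a forward integral curve of $X$ which is maximal in $O$ and stays in $\Sigma$.
\end{proposition}

\section{A cubic estimate on the increments}\label{S:cubic}

This section is devoted to the following estimate, on which all the other results rest.

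\begin{proposition}\label{p:cubic}
Let $u$ be a continuous admissible solution in $\Omega$. Every point of $\Omega$ has a neighbourhood $O$ such that, for all nonnegative $\varphi\in C_c^\infty(O)$,
\[
\I(h)\doteq\iint\varphi(t,x)\,\frac1h\int_0^h|u(t,x+s)-u(t,x)|^3\,ds\,dx\,dt=o(h)\qquad\text{as }h\downarrow0 .
\]
\end{proposition}

We centre the Riemann coordinates at the value $u_0$ of $u$ at the given point. In this section $c$ and $C$ depend only on the system near $u_0$ and on $\|g\|_{L^\infty}$. In particular they do not depend on $\varphi$, on $h$, or on the small parameter $\delta$, which is chosen at the end. Take $r$ so that Lemma~\ref{l:adapted} holds for both families. Take $O$ so that $u(O)$ lies in a ball of $\U$ contained in $U(\Q_{r/2})$.

From now on $(t,x)$ ranges in a compact neighbourhood of $\operatorname{supp}\varphi$ in $O$, and $x<y<x+6h$. We measure oscillations by
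\[
u^*(t,x)\doteq\sup_{0<|s|\le6h}\frac1s\int_0^s|u(t,x+\sigma)-u(t,x)|\,d\sigma,\qquad
\beta\doteq u^*(t,x)+u^*(t,y)+h .
\]
Comparing with the average over $[x,y]$ gives $|u(t,y)-u(t,x)|\le\beta$. By continuity $\sup\beta\to0$ as $h\to0$, and we take $h$ so small that $\beta\le\delta$. The first lemma does not involve the equation.

\begin{lemma}\label{l:max}
It holds $\displaystyle\frac1h\iint\int_x^{x+6h}\varphi(t,x)\,\beta^3\,dy\,dx\,dt\le C\,\I(h)+o(h)$.
\end{lemma}

\begin{proof}
All increments below tend to zero uniformly. Thus shifting the argument of $\varphi$ by $O(h)$ costs $o(h)$, and it suffices to bound $\iint\varphi\,(u^*)^3$. Fix $t$, an interval $I$ of length $h$, and the concentric interval $I'$ of length $13h$. For every vector $b$, the Hardy--Littlewood inequality applied to $|u-b|\one_{I'}$ gives $\int_I(u^*)^3\le C\int_{I'}|u-b|^3$. Average over $b=u(t,x')$, $x'\in I'$, and sum over a partition into intervals $I$. This yields the bound $C\I(13h)+o(h)$. Splitting each increment into $13$ equal steps gives $\I(13h)\le13^3\I(h)+o(h)$.
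\end{proof}

We now choose the reference state $v$. Let $\rho$ be a smooth probability density supported in $(0,1)$, and set
\[
u_h(t,x)\doteq\int\rho(s)u(t,x+hs)\,ds,\qquad\xi\doteq w(u_h),\qquad v\doteq(\xi(t,x),k),\quad k\in[-r,r].
\]
Since $\partial_tu_h=g_h-\partial_x(f(u))_h$, the function $\xi$ is Lipschitz, and
\begin{equation}\label{e:xi}
|w(t,x)-\xi(t,x)|+|w(t,y)-\xi(t,x)|+h|\nabla\xi(t,x)|\le C\beta\qquad\text{a.e.}
\end{equation}

To differentiate in time we regularize at a much smaller scale. Choose $\eps\le h$ so that $u$ oscillates by at most $h^3$ on balls of radius $\eps$ in the region under consideration. For frozen $v$, let $A_\eps(t,s;v)$ be the space-time mollification of $A(u(\cdot);v)$ at scale $\eps$, with a nonnegative kernel. We abbreviate
\[
A[s]\doteq A_\eps\big(t,s;(\xi(t,x),k)\big).
\]
We define $B[s]$, $R[s]$, $S[s]$ in the same way, and we set $V[s]\doteq S[s]/R[s]$ and $F[s]\doteq B[s]-V[s]A[s]$. These quantities, and their first derivatives in $v$, differ by $O(h^3)$ from the corresponding values at $(u(t,s);v)$. Note that $h^3\le\delta\beta^2$. Since the pairs belong to $\E$, for frozen $v$ we have
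\begin{equation}\label{e:prod}
|\partial_tA_\eps+\partial_sB_\eps|+|\partial_tR_\eps+\partial_sS_\eps|\le Cn_\eps,
\end{equation}
where $n_\eps$ is the mollification of $|g|+|\mu|$. As $n_\eps$ is bounded in $L^1_{\rm loc}$, the function
\begin{equation}\label{e:N}
N\doteq h\,n_\eps(t,x)+h\,n_\eps(t,y)+\int_x^yn_\eps(t,s)\,ds
\quad\text{satisfies}\quad\frac1h\iint\int_x^{x+6h}N\,dy\,dx\,dt=O(h).
\end{equation}

By \eqref{e:a}, if $\delta$ is small then $A[s]$ is positive for $k=-r$ and negative for $k=r$, and its derivative in $k$ lies in $[-2,-\frac12]$. Hence for $[s_1,s_2]\subset[x,y]$ there is exactly one $k=\bar k(s_1,s_2)$ for which the average of $A[\cdot]$ on $[s_1,s_2]$ vanishes. If $s_1=s_2$ the average is the point value. The function $\bar k$ is continuous, so
\[
J_x\doteq\{\bar k(x,s):s\in[x,y]\},\qquad J_y\doteq\{\bar k(s,y):s\in[x,y]\}
\]
are compact intervals, and both contain $\bar k(x,y)$. Set $J\doteq J_x\cup J_y$.

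For $k=z(t,x)$, by \eqref{e:a} and \eqref{e:xi}, the average of $A[\cdot]$ on $[x,s]$ is $O(\beta)$ and $A[x]=O(\beta^2)$. Hence $J_x$ lies within $C\beta$ of $z(t,x)$, and $|\bar k(x,x)-z(t,x)|\le C\beta^2$. The same holds at $y$. We conclude that
\begin{gather}
|J|\le C\beta,\qquad|z(t,y)-z(t,x)|\le|J_x|+|J_y|+C\beta^2,\label{e:J}\\
|u(t,x)-v|+|u(t,y)-v|+\frac1h\int_x^y|u(t,s)-v|\,ds\le C\beta\qquad\text{for }k\in J.\label{e:near}
\end{gather}

The quantity that we follow in time is
\[
M(t,x,y,k)\doteq\max_{[x,y]}H+\min_{[x,y]}H-H(y),\qquad\text{where }H(s)\doteq\int_x^sA[\sigma]\,d\sigma ,
\]
and we differentiate it along the Lipschitz vector field $\X\doteq\partial_t+V[x]\partial_x+V[y]\partial_y$. The next lemma replaces Dafermos' estimate. The strips are the intervals between an endpoint and an extremal point of $H$.

\begin{lemma}\label{l:strip}
The function $M$ is Lipschitz. For a.e.\ $(t,x,y,k)$ it holds $|M|\le Ch\beta\,\one_J(k)$ and
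\[
\X M\ge c\,(z(t,x)-k)^2\one_{J_x}(k)+c\,(z(t,y)-k)^2\one_{J_y}(k)-C(\delta\beta^2+N)\one_J(k).
\]
\end{lemma}

\begin{proof}
Fix $\theta\in[0,1]$ and put $s=x+\theta(y-x)$. Then $H(s)$ is a Lipschitz function of $(t,x,y,k)$, uniformly in $\theta$. It is differentiable whenever $\xi$ is differentiable at $(t,x)$, and there
\[
\X\big(H(s)\big)=F[x]-B[s]+\big((1-\theta)V[x]+\theta V[y]\big)A[s]+e(s),
\]
where
\[
e(s)\doteq\int_x^s\big(\partial_tA_\eps+\partial_\sigma B_\eps+(\X\xi)\,\partial_\xi A_\eps\big)(t,\sigma;v)\,d\sigma .
\]
If $s\in\{x,y\}$ or $A[s]=0$, this reduces to $F[x]-F[s]+e(s)$. In particular it does so at any maximum point $s^+$ and any minimum point $s^-$ of $H$.

Where $\max H$ is differentiable, it has the same gradient as $H(s)$ with $\theta$ frozen at a maximizer, because the latter touches it from below. A similar remark applies to $\min H$. Therefore, almost everywhere,
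\begin{equation}\label{e:XM}
\X M=F[x]+F[y]-F[s^+]-F[s^-]+e(s^+)+e(s^-)-e(y).
\end{equation}

We discard the null set where $k$ equals $\bar k(x,y)$ or an endpoint of $J_x$ or $J_y$. Suppose $k>\bar k(x,y)$, so that $H(y)<0=H(x)$; in the opposite case one exchanges $s^+$ and $s^-$.
\begin{itemize}
\item If $k\notin J_x$, then $H$ has no zero in $(x,y]$, so $s^+=x$. If $k\in J_x$, then $H$ takes positive values, so $s^+\in(x,y)$.
\item If $k\notin J_y$, then $H-H(y)$ has no zero in $[x,y)$, so $s^-=y$. If $k\in J_y$, then $H-H(y)$ takes negative values, so $s^-\in(x,y)$.
\end{itemize}
For $k\notin J$ it follows that $M=0$ and that the right-hand side of \eqref{e:XM} vanishes.

Let $k\in J$. By \eqref{e:a} and \eqref{e:near} we have $|M|\le3\int_x^y|A[s]|\,ds\le Ch\beta$. By \eqref{e:b}, \eqref{e:xi}, \eqref{e:prod} and \eqref{e:near} we have $|e(s)|\le C(N+\delta\beta^2)$. If $k\notin J_x$, then $F[x]-F[s^+]=0$. If $k\in J_x$, then $A[s^+]=0$, and the upper bound in \eqref{e:c} gives $F[s^+]\le Ch^3$. Together with the lower bound in \eqref{e:c} this yields
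\[
F[x]-F[s^+]\ge c\,(z(t,x)-k)^2-C\delta\beta^2 .
\]
The difference $F[y]-F[s^-]$ is treated in the same way.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cubic}]
We integrate Lemma~\ref{l:strip} against a weight which is almost conserved by the flow of $\X$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$, and set
\[
L\doteq\int_x^yR[s]\,ds,\qquad W\doteq R[x]\,R[y]\,\chi(L/h).
\]
Then $0\le W\le4$. Moreover $W\ge\frac14$ for $y\le x+h$, and $W=0$ for $y=x+6h$. The divergence of $W\X$ in the variables $(t,x,y)$ is
\[
\chi R[y]\big(\partial_tR[x]+\partial_xS[x]\big)+\chi R[x]\big(\partial_tR[y]+\partial_yS[y]+V[x]\partial_xR[y]\big)+\frac{\chi'}hR[x]R[y]\,\X L ,
\]
where the derivatives also act on $\xi(t,x)$. In $\X L$ the boundary terms cancel, because $VR=S$, and we are left with
\[
\X L=\int_x^y\big(\partial_tR_\eps+\partial_sS_\eps+(\X\xi)\,\partial_\xi R_\eps\big)(t,s;v)\,ds .
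\]
The terms with frozen $v$ are controlled by \eqref{e:prod}. Those containing $\nabla\xi$ are controlled by \eqref{e:b}, \eqref{e:xi} and \eqref{e:near}. Thus
\begin{equation}\label{e:div}
h\,|\operatorname{div}(W\X)|\le C(\beta^2+N)\qquad\text{for }k\in J .
\end{equation}

The Lipschitz function $\varphi WM$ vanishes for $y=x$ and for $y=x+6h$. Integrating by parts for fixed $k$, and then integrating over $k\in[-r,r]$, we get
\[
\int\varphi W\,\X M=-\int\varphi M\operatorname{div}(W\X)-\int WM\,\X\varphi .
\]
On the right we use \eqref{e:div} and $\int|M|\,dk\le Ch\beta^2$. On the left we use Lemma~\ref{l:strip}, and we keep the nonnegative terms only for $y\le x+h$. By \eqref{e:J},
\[
\int_{J_x}(z(t,x)-k)^2dk+\int_{J_y}(z(t,y)-k)^2dk\ge\frac{|J_x|^3+|J_y|^3}{12}\ge c\,|z(t,y)-z(t,x)|^3-C\beta^6 .
\]
Recalling that $|J|\le C\beta$ and $\beta\le\delta$, we arrive at
\[
\frac1h\iint\int_x^{x+h}\varphi\,|z(t,y)-z(t,x)|^3\le\frac Ch\iint\int_x^{x+6h}\big(\delta\varphi\beta^3+\varphi\beta N+h|\nabla\varphi|\beta^2\big).
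\]
The last two terms contribute $o(h)$, by \eqref{e:N} and because $\sup\beta\to0$. Adding the same inequality for $w$ and applying Lemma~\ref{l:max}, we obtain
\[
\I(h)\le C\delta\,\I(h)+o(h).
\]
Since $C$ does not depend on $\delta$, we may choose $\delta<1/(2C)$.
\end{proof}

The commutator argument of Constantin, E and Titi \cite{CET} now gives access to all the other entropies.

\begin{corollary}\label{c:chain}
Let $u$ be a continuous admissible solution and let $O\subset\Omega$ be open. Let $(A,B)(t,\cdot)$ be entropy pairs on a neighbourhood of $u(O)$, depending smoothly on $t$. Then
\[
\partial_t[A(t,u)]+\partial_x[B(t,u)]=A_t(t,u)+DA(t,u)\,g\qquad\text{in }\mathcal D'(O).
\]
\end{corollary}

\begin{proof}
The claim is local. We have $\partial_tu_h+\partial_xf(u_h)=g_h-\partial_xm_h$ with $m_h\doteq(f(u))_h-f(u_h)$, and
\[
|m_h|\le\frac Ch\int_0^h|u(t,x+s)-u(t,x)|^2ds,\qquad|\partial_xu_h|\le\frac C{h^2}\int_0^h|u(t,x+s)-u(t,x)|\,ds .
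\]
Multiply the equation by $\psi\,DA(t,u_h)$, where $\psi$ is a test function with small support, and choose $\varphi\ge|\psi|$. By H\"older's inequality, the error $\iint\partial_x(\psi DA(t,u_h))\,m_h$ is $O(\I(h)/h)+o(1)$, which tends to zero. The other terms converge because $u_h\to u$ locally uniformly and $g_h\to g$ in $L^1_{\rm loc}$.
\end{proof}

\section{H\"older regularity}\label{S:holder}

We can now state and prove the regularity theorem.

\begin{theorem}\label{t:holder}
Let $u$ be a continuous admissible solution of \eqref{e:law} in $\Omega$. Then $u\in C^{0,1/2}_{\rm loc}(\Omega)$. The local Riemann coordinates $w$ and $z$ are locally Lipschitz along every $1$- and every $2$-characteristic respectively, with locally uniform constants. If $g=0$, then $u$ is locally Lipschitz in $\Omega$.
\end{theorem}

We work in an open set $O\subset\Omega$ with $u(O)\subset\Q_{r_0/2}$, where $r_0$ is given by Lemma~\ref{l:exact} for both families. Set
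\[
G\doteq\|Dz(u)\,g\|_{L^\infty(O)},\qquad\bar\lambda\doteq\max_{\Q_{r_0}}\big(|\lambda_1|+|\lambda_2|\big).
\]
Let $\gamma_1,\gamma_2$ be $2$-characteristics such that the region between them lies in $O$. Corollary~\ref{c:chain} and the divergence theorem give, for a.e.\ $t$,
\begin{equation}\label{e:mass}
\frac d{dt}\int_{\gamma_1(t)}^{\gamma_2(t)}\Theta^k(u)\,dx=j^k\big(u(t,\gamma_2(t))\big)-j^k\big(u(t,\gamma_1(t))\big)+\int_{\gamma_1(t)}^{\gamma_2(t)}D\Theta^k(u)\,g\,dx .
\end{equation}
The integral on the left is comparable to $\gamma_2-\gamma_1$. Its advantage over the distance itself is that, by \eqref{e:j}, the sign and size of the boundary terms are determined by $z$ alone.

\begin{lemma}\label{l:char}
Through every $(t_0,x_0)\in O$ pass $2$-characteristics $\gamma^+$ and $\gamma^-$, maximal in $O$, such that
\[
z(t,\gamma^+(t))\ge z(t_0,x_0)-G|t-t_0|,\qquad z(t,\gamma^-(t))\le z(t_0,x_0)+G|t-t_0| .
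\]
\end{lemma}

\begin{proof}
We construct $\gamma^+$ for $t\ge t_0$. The argument does not use the sign of $\partial_z\lambda_2$, so the other cases follow by changing the sign of $z$ or of $(t,x)$. Set
\[
\zeta(t,x)\doteq z(t,x)-z(t_0,x_0)+G(t-t_0),\qquad\Sigma\doteq\{\zeta\ge0\},\qquad X\doteq(1,\lambda_2(u)).
\]
We check the hypothesis of Proposition~\ref{p:nagumo}. Let $\mathcal B\subset O$ be a closed ball with centre $m$ which meets $\Sigma$ only at $p\in\partial\mathcal B$. Then $\zeta(p)=0$ and $\zeta<0$ elsewhere in $\mathcal B$.

Let $\psi$ be smooth, zero on $(-\infty,0]$ and positive on $(0,\infty)$. For $0<\eps<r_0/2$ put $k_0(t)\doteq z(t_0,x_0)-G(t-t_0)-\eps$ and
\[
(P,Q)(t,u)\doteq\int_{-r_0}^z\psi(k-k_0(t))\,(\Theta^k,\Psi^k)(u)\,dk .
\]
This is an entropy pair for each $t$, because $j^k=0$ at $k=z$. On $\mathcal B$ we have $z-k_0=\zeta+\eps\le\eps$. Hence $k_0>-r_0$ and $|Q-\lambda_2P|\le C\eps P$ there. By Corollary~\ref{c:chain} and an integration by parts in $k$, near $\mathcal B$ it holds
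\[
\partial_tP+\partial_xQ=\psi(z-k_0)\,\Theta^k\big|_{k=z}\big(G+Dz\,g\big)+\int_{-r_0}^z\psi(k-k_0)\big(D\Theta^kg-G\,\partial_k\Theta^k\big)\,dk\ge-CP .
\]
We test with the Lipschitz function $\phi\doteq(|p-m|^2-|\cdot-m|^2)_+$ and find
\[
\int_{\mathcal B}P\,\big(X\cdot\nabla\phi-C\eps|\nabla\phi|-C\phi\big)\le0 .
\]
In $\mathcal B$ the function $P$ is nonnegative, and it is positive exactly where $\zeta>-\eps$. This set has positive measure and shrinks to $p$ as $\eps\to0$. On it the bracket converges uniformly to $2X(p)\cdot(m-p)$, which is therefore nonpositive.
\end{proof}

The next step adapts the non-crossing argument of \cite[\S~3]{CMP}.

\begin{lemma}\label{l:cross}
Let $0<\tau_0\le1$, $d\doteq x_2-x_1>0$ and $I\doteq[x_1-\bar\lambda\tau_0,\,x_2+\bar\lambda\tau_0]$. If $[t_0,t_0+\tau_0]\times I\subset O$, then
\[
z(t_0,x_1)-z(t_0,x_2)\le C\Big(\frac d{\tau_0}+\sqrt{Gd}\Big).
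\]
If $[t_0-\tau_0,t_0]\times I\subset O$, the same bound holds for $z(t_0,x_2)-z(t_0,x_1)$. The constant depends only on the system on $\Q_{r_0}$ and on an upper bound for $\|g\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Assume that $a\doteq z(t_0,x_1)-z(t_0,x_2)>0$. Let $k$ be the midpoint of the two values and let $\tau\doteq\min\{\tau_0,a/(4G)\}$, with $\tau=\tau_0$ if $G=0$. Lemma~\ref{l:char} provides characteristics $\gamma_i$ from $(t_0,x_i)$ with
\[
z(t,\gamma_1(t))\ge k+\frac a4,\qquad z(t,\gamma_2(t))\le k-\frac a4\qquad\text{for }t_0\le t\le t_0+\tau .
\]
They cannot meet during this time, so $L(t)\doteq\int_{\gamma_1}^{\gamma_2}\Theta^k(u)\,dx$ stays positive. By \eqref{e:j} and \eqref{e:mass}, $L'\le-ca+CL$. Since $L(t_0)\le2d$ and $\tau\le1$, we get $a\tau\le Ca\tau e^{-C\tau}\le Cd$ after enlarging the constants. This is the first claim. The second is proved in the same way, following the characteristics backward.
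\end{proof}

\begin{example}
The exponent $\frac12$ cannot be improved for any system. For small $y\doteq x-\lambda_2(u_0)t$, let $u\doteq U(0,\operatorname{sign}(y)\sqrt{|y|})$. This continuous $W^{1,1}_{\rm loc}$ function solves \eqref{e:law} with the bounded source
$g=(\lambda_2(u)-\lambda_2(u_0))\,U_z/(2\sqrt{|y|})$,
and it satisfies \eqref{e:entropy} with equality.
\end{example}

\begin{proof}[Proof of Theorem~\ref{t:holder}]
By Lemma~\ref{l:cross} for both families, $u$ has locally in $x$ the modulus of continuity
\[
\omega(d)=C\big(d+\sqrt{\|g\|_{L^\infty}d}\big).
\]
By \eqref{e:law}, the average of $u$ on $[x,x+d]$ has time derivative at most $C\omega(d)/d+\|g\|_{L^\infty}$. Hence $|u(t+d,x)-u(t,x)|\le C\omega(d)+\|g\|_{L^\infty}d$. This proves the H\"older and the Lipschitz bounds.

Now let $k=z(t_0,x_0)$. For small $\tau$, let $a(\tau)$ be the supremum of $|z-k|$ for $|t-t_0|\le\tau$ along all $2$-characteristics through $(t_0,x_0)$. By \eqref{e:mass} and Gronwall's lemma, any two of them stay within distance $C\tau a(\tau)$. We compare an arbitrary one with $\gamma^+$ and $\gamma^-$ by means of the H\"older bound, and obtain
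\[
a(\tau)\le G\tau+C\sqrt{\tau a(\tau)} .
\]
Thus $a(\tau)\le C\tau$, locally uniformly in $(t_0,x_0)$.
\end{proof}

\section{Finer H\"older regularity}\label{S:fine}

The behaviour in the example above is confined to a negligible set.

\begin{proposition}\label{p:fine}
Let $u$ be a continuous admissible solution in $\Omega$. For a.e.\ $(t,x)\in\Omega$ it holds $u(t,x+h)-u(t,x)=o(\sqrt{|h|})$ as $h\to0$.
\end{proposition}

We use Lebesgue points of the source with respect to tubes around characteristics. This covering is due to Caravenna; see \cite[\S~4]{CMP}. Let $O$ be as in \S~\ref{S:holder}. For $p=(t_p,x_p)\in O$ and small $r>0$ consider the open set
\[
T(p,r)\doteq\big\{(t,x):|t-t_p|<r,\ |x-\gamma(t)|<r^2\text{ for some $2$-characteristic $\gamma$ through }p\big\}.
\]

\begin{lemma}\label{l:vitali}
For every $b\in L^\infty(O)$ and a.e.\ $p\in O$ it holds $\int_{T(p,r)}|b-b(p)|=o(r^3)$.
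\end{lemma}

\begin{proof}
We argue on a compact subset of $O$. Suppose that two $2$-characteristics have distance at most $r^2$ at time $t_0$. By Theorem~\ref{t:holder}, for $|t-t_0|\le r$ the values of $z$ along them are within $Cr$ of a single constant $k$. By \eqref{e:mass}, their distance then stays below $Cr^2$. It follows that $4r^3\le|T(p,r)|\le Cr^3$, and that $T(p',r)\subset T(p,Cr)$ whenever $T(p',r)$ meets $T(p,r)$. These doubling and engulfing properties imply the Vitali covering lemma and the differentiation theorem \cite[Chapter~I, \S~3]{St}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fine}]
It suffices to consider $z$. Let $p$ be a point at which Lemma~\ref{l:vitali} holds for $b=Dz(u)\,g$, say $p=(0,0)$. Put $k\doteq z(p)$ and $2\kappa\doteq(\Theta^k\partial_z\lambda_2)(u(p))>0$. Fix a $2$-characteristic $\gamma$ through $p$ and define
\[
y(t,x)\doteq\int_{\gamma(t)}^x\Theta^k(u(t,\sigma))\,d\sigma,\qquad
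Z_r\Big(\frac tr,\frac{y(t,x)}{r^2}\Big)\doteq\frac{z(t,x)-k}r .
\]
The map $(t,x)\mapsto(t,y)$ is bi-Lipschitz near $p$, with
\[
y_x=\Theta^k(u),\qquad y_t=-\Psi^k(u)-j^k\big(u(t,\gamma(t))\big)+O(|y|).
\]
A bounded set in the variables $(s,Y)=(t/r,y/r^2)$ corresponds to a subset of $T(p,Cr)$. On it, by Theorem~\ref{t:holder}, the functions $Z_r$ are uniformly bounded, uniformly H\"older in $Y$, and uniformly Lipschitz along the images of the characteristics. These images have bounded slope by \eqref{e:mass}. Thus every sequence $r\to0$ has a subsequence along which $Z_r$ converges locally uniformly in $\R^2$ to some $Z$ with $Z(0,0)=0$.

Consider the entropy pair $(A,B)\doteq\int_k^z(\Theta^l,\Psi^l)\,dl$. On $T(p,Cr)$ we have $z-k=O(r)$, and \eqref{e:j} gives
\begin{gather*}
\frac A{\Theta^k}=z-k+o(r),\qquad j^k=2\kappa(z-k)+o(r),\\
B-\frac{\Psi^k}{\Theta^k}A=\kappa(z-k)^2+o(r^2),\qquad\frac{DA\,g}{\Theta^k}=b+o(1).
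\end{gather*}
Test $\partial_tA+\partial_xB=DA\,g$ with $r^{-3}\phi(t/r,y/r^2)$, where $\phi\in C_c^\infty(\R^2)$, and change variables. By the choice of $p$, in the limit we obtain
\[
\partial_sZ+\kappa\,\partial_Y\big(Z^2-2Z(s,0)Z\big)=b(p)\qquad\text{in }\mathcal D'(\R^2).
\]
In the variables $s$ and $Y'\doteq Y+2\kappa\int_0^sZ(\sigma,0)\,d\sigma-\kappa b(p)s^2$, the function $\widehat Z\doteq Z-b(p)s$ is a continuous solution of $\partial_s\widehat Z+\kappa\,\partial_{Y'}\widehat Z^2=0$ in the whole plane. Such a solution is constant along its characteristics \cite{Daf06}. These are then entire straight lines, and two of them carrying different values would cross. Hence $\widehat Z$ is constant, and $Z(0,\cdot)=0$.

We have shown that $Z_r(0,\cdot)\to0$ locally uniformly as $r\to0$. Taking $r=\sqrt{|h|}$ gives the claim.
\end{proof}

\section{Uniqueness of continuous entropy solutions}\label{S:unique}

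In this section $g=0$.

\begin{definition}
A \emph{bounded entropy solution} on $[0,T)\times\R$ is a measurable function with values in a compact subset of $\U$ which satisfies \eqref{e:law} and \eqref{e:entropy} in $\mathcal D'((0,T)\times\R)$, and which converges to its initial datum in $L^1_{\rm loc}(\R)$ as $t\downarrow0$ outside a null set of times.
\end{definition}

The main example is isentropic gas dynamics,
\begin{equation}\label{e:euler}
\partial_t\varrho+\partial_x(\varrho\mathsf v)=0,\qquad\partial_t(\varrho\mathsf v)+\partial_x\big(\varrho\mathsf v^2+\mathsf p(\varrho)\big)=0,\qquad\mathsf p'>0,\quad\mathsf p''\ge0,
\end{equation}
where $\U=\{\varrho>0\}$ and $\eta$ is the physical energy.

\begin{theorem}\label{t:unique}
For every compact set $\mathcal K\subset\U$ there is $\eps_0>0$ such that the following holds. Let $u$ and $\tilde u$ be bounded entropy solutions on $[0,T)\times\R$ with the same initial datum, and assume that $u\in C^0([0,T)\times\R;\mathcal K)$. Then $\tilde u=u$ a.e.\ in each of the following cases:
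\begin{enumerate}
\item $\|\tilde u-u\|_{L^\infty}\le\eps_0$;
\item $\tilde u$ is continuous on $[0,T)\times\R$;
\item the system is \eqref{e:euler}.
\end{enumerate}
\end{theorem}

By Theorem~\ref{t:holder}, $u$ is locally Lipschitz for $t>0$. It need not be Lipschitz up to $t=0$, as one sees from a simple wave whose initial profile is an increasing Cantor function. However, the first estimate of Lemma~\ref{l:cross} only looks forward in time, so it is uniform up to $t=0$. We combine it with the relative entropy method of \cite{Daf79,DiP}. We use a weight, as is done for rarefaction waves in \cite{CFK}; for the role of one-sided bounds see also \cite{GJK}.

\begin{proof}
Set
\begin{align*}
\hat\eta&\doteq\eta(\tilde u)-\eta(u)-D\eta(u)(\tilde u-u),\\
\hat q&\doteq q(\tilde u)-q(u)-D\eta(u)\big(f(\tilde u)-f(u)\big),\\
\hat f&\doteq f(\tilde u)-f(u)-Df(u)(\tilde u-u).
\end{align*}
Since $u$ is locally Lipschitz for $t>0$, the relative entropy inequality of \cite{Daf79,DiP} holds:
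\begin{equation}\label{e:rel}
\partial_t\hat\eta+\partial_x\hat q\le-D^2\eta(u)(\partial_xu,\hat f)\qquad\text{in }\mathcal D'((0,T)\times\R).
\end{equation}

\smallskip\noindent\textbf{Case 1.}
Cover $\mathcal K$ by the interiors of finitely many coordinate squares $\Q_{r_0/2}$. Where $u$ takes values in one of them, let $\alpha\doteq e^{\nu(z-w)}$, evaluated at $u$, with $\nu>0$ to be chosen. We have $w_t+\lambda_1w_x=0$ and $z_t+\lambda_2z_x=0$ a.e., so \eqref{e:rel} gives
\begin{equation}\label{e:weighted}
\partial_t(\alpha\hat\eta)+\partial_x(\alpha\hat q)\le-\alpha\,(w_x\Gamma_1+z_x\Gamma_2),
\end{equation}
where
\[
\Gamma_1\doteq\nu(\hat q-\lambda_1\hat\eta)+D^2\eta(U_w,\hat f),\qquad
\Gamma_2\doteq\nu(\lambda_2\hat\eta-\hat q)+D^2\eta(U_z,\hat f).
\]
Since $D^2\eta\,Df$ is symmetric, $U_w$ and $U_z$ are orthogonal for $D^2\eta$. Call $e_1,e_2>0$ their squared lengths, and write $\tilde u-u=bU_w+aU_z$. Up to cubic terms,
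\begin{gather*}
\hat\eta=\tfrac12(e_1b^2+e_2a^2),\qquad\hat q=\tfrac12(\lambda_1e_1b^2+\lambda_2e_2a^2),\\
D^2\eta(U_z,\hat f)=e_2\,Dz\,\hat f=\tfrac12e_2(\partial_z\lambda_2)\,a^2+O(|ab|+b^2).
\end{gather*}
Here we used $Dz\,D^2f(U_z,U_z)=\partial_z\lambda_2$, which follows by differentiating $Df\,U_z=\lambda_2U_z$. Since $\lambda_2>\lambda_1$, the quadratic part of $\Gamma_2$ is positive definite for large $\nu$, and so is that of $\Gamma_1$. We fix such a $\nu$. Then we choose $\eps_0$ and $\Lambda$, depending only on the system and on $\mathcal K$, so that for $|\tilde u-u|\le\eps_0$
\begin{equation}\label{e:Gamma}
0\le\Gamma_i\le C\hat\eta,\qquad|\hat q|\le\Lambda\hat\eta,\qquad c|\tilde u-u|^2\le\hat\eta\le C|\tilde u-u|^2 .
\end{equation}

Let $\mathcal T\doteq\{0\le t\le T',\ |x|\le\ell-\Lambda t\}$ with $T'<T$ and $\ell>\Lambda T'$. We claim that if $|\tilde u-u|\le\eps_0$ a.e.\ in $\mathcal T$, then $\tilde u=u$ a.e.\ in $\mathcal T$.

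By uniform continuity there is $\tau>0$ such that $u$ maps every triangle
\[
\Delta\doteq\{t_0\le t\le t_1,\ |x-x_1|\le\Lambda(t_1-t)\}\subset\mathcal T,\qquad t_1-t_0\le\tau,
\]
into the interior of one of the squares. The same is then true for a neighbourhood of $\Delta$ in $[0,T)\times\R$. Apply the first estimate of Lemma~\ref{l:cross} to both families, with $G=0$ and a fixed small $\tau_0$. It gives a constant $K$ such that
\begin{equation}\label{e:onesided}
w_x\ge-K,\qquad z_x\ge-K\qquad\text{a.e.\ in }\Delta,
\end{equation}
even when $t_0=0$. Let $E(t)$ be the integral of $\alpha\hat\eta$ over the section of $\Delta$ at time $t$. By \eqref{e:weighted}, \eqref{e:Gamma} and \eqref{e:onesided},
\[
E(t)\le e^{CK(t-s)}E(s)\qquad\text{for a.e. }t_0<s<t<t_1 .
\]
If $t_0=0$, then $E(s)\to0$ as $s\downarrow0$ outside a null set. If $\tilde u=u$ in $\mathcal T$ up to some time larger than $t_0$, then $E(s)=0$ for a.e.\ $s$ near $t_0$. In both situations $\tilde u=u$ a.e.\ in $\Delta$. Advancing by time steps $\tau/2$ proves the claim, and Case~1 follows since $\ell$ and $T'$ are arbitrary.

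\smallskip\noindent\textbf{Case 2.}
Let $t_*\in[0,T']$ be the largest time such that $\tilde u=u$ in $\mathcal T\cap\{t\le t_*\}$. If $t_*<T'$, uniform continuity gives $|\tilde u-u|\le\eps_0$ in $\mathcal T$ up to a slightly later time. The claim of Case~1 then contradicts the maximality of $t_*$.

\smallskip\noindent\textbf{Case 3.}
The Riemann coordinates are $w,z=\mathsf v\mp\int^\varrho\sqrt{\mathsf p'(s)}\,ds/s$. Hence Lemma~\ref{l:cross} gives, as for \eqref{e:onesided}, a lower bound for $\partial_x\mathsf v$ on each compact subset of $[0,T)\times\R$. The right-hand side of \eqref{e:rel} equals
\[
-\partial_x\mathsf v\,\Big[\tilde\varrho(\tilde{\mathsf v}-\mathsf v)^2+\mathsf p(\tilde\varrho)-\mathsf p(\varrho)-\mathsf p'(\varrho)(\tilde\varrho-\varrho)\Big].
\]
Both solutions take values in a compact convex subset of $\U$. There $\hat\eta$ is comparable to $|\tilde u-u|^2$, the bracket lies between $0$ and $C\hat\eta$, and $|\hat q|\le\Lambda\hat\eta$ for some $\Lambda$. Gronwall's lemma on $\mathcal T$ concludes the proof, with no weight and no smallness assumption.
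\end{proof}

\begin{remark}
Letting $t\downarrow0$ in \eqref{e:onesided}, we see that the Riemann coordinates of the initial datum have difference quotients locally bounded from below. A continuous datum without this property has no continuous bounded entropy solution on any time interval.
\end{remark}

\appendix

\section{Entropies adapted to a reference state}\label{S:app}

We construct the pairs used in \S~\ref{S:cubic} by prescribing their derivatives at the reference state.

\begin{proof}[Proof of Lemma~\ref{l:adapted}]
For each state $v$ near $u_0$, the linear map
\[
\E\to\R^5,\qquad(A,B)\mapsto(A,B,A_w,A_z,A_{ww})(v)
\]
is injective. Indeed, if $DA(v)=0$ and $\eta$ has coefficient $m$ in $A$, then $A_{ww}(v)=m\,D^2\eta(U_w,U_w)$. An element of the kernel thus has $m=0$, so $A$ is affine in the conserved variables. Hence $A$ vanishes identically, and so does $B$. The map is therefore an isomorphism, and its inverse is smooth in $v$.

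We define three pairs by the following values at $u=v$:
\[
\begin{array}{c|ccccc}
\text{pair}&\text{entropy}&\text{flux}&\partial_w&\partial_z&\partial_{ww}\\\hline
(R,S)&\vartheta&\lambda_2\vartheta&\vartheta_w&0&0\\
(A^0,B^0)&0&0&0&\vartheta&0\\
(A^1,B^1)&0&0&0&0&2/(\lambda_2-\lambda_1)
\end{array}
\]
We set $(A,B)\doteq(A^0,B^0)+\delta(A^1,B^1)$. Write $a=z-k$, $b=w-\xi$ and $d=\sqrt{a^2+b^2}$. All the error terms below are uniform in $\delta\le1$.

\smallskip\noindent\emph{Proof of \eqref{e:a}.}
By Taylor's formula $A=\vartheta(v)a+O(d^2)$, which gives the third bound. Differentiating $A(v;v)=0$ in $k$ gives $\partial_kA(v;v)=-\vartheta(v)$. Since $\vartheta(0,0)=1$, the first two bounds hold for small $r$.

\smallskip\noindent\emph{Proof of \eqref{e:b}.}
We differentiate the entries of the table with respect to $\xi$. At $u=v$ we find
\[
\partial_\xi R=\vartheta_w-R_w=0,\qquad\partial_\xi S=\partial_w(\lambda_2\vartheta)-\lambda_1\vartheta_w=0,\qquad\partial_\xi A^0=\partial_\xi A^1=0 .
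\]
Moreover \eqref{e:wave} gives $A^0_{wz}=\vartheta_w$ at $u=v$, so that there
\[
\partial_\xi A^0_w=-A^0_{ww}=0,\qquad\partial_\xi A^0_z=\vartheta_w-A^0_{wz}=0 .
\]
Thus $\partial_\xi R$, $\partial_\xi S$ and $\partial_\xi A^1$ are $O(d)$, while $\partial_\xi A^0=O(d^2)$. Since $d\le3r\le3\delta$, \eqref{e:b} follows.

\smallskip\noindent\emph{Proof of \eqref{e:c}.}
By \eqref{e:pair}, the derivatives of $B-\lambda_2(v)A$ in $w$ and $z$ are $(\lambda_1-\lambda_2(v))A_w$ and $(\lambda_2-\lambda_2(v))A_z$. Hence, with coefficients evaluated at $v$,
\[
B-\lambda_2(v)A=\tfrac12\vartheta(\partial_z\lambda_2)\,a^2+\vartheta(\partial_w\lambda_2)\,ab-\delta b^2+O(d^3).
\]
In the same way $S/R-\lambda_2(v)=(\partial_w\lambda_2)\,b+O(d^2)$. The mixed term therefore cancels in $F$:
\[
F=\tfrac12\vartheta(\partial_z\lambda_2)\,a^2-\delta b^2+O(d^3).
\]
Take $r$ so small that the remainder is at most $\frac\delta2d^2$ in absolute value. By genuine nonlinearity, for small $\delta$ we get
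\[
ca^2-\tfrac32\delta b^2\le F\le Ca^2-\tfrac12\delta b^2 .
\]
Finally, $A=\vartheta(v)a+O(d^2)$ gives $a^2\le C(A^2+b^4)$. For small $r$ the term $b^4$ is absorbed by $-\frac12\delta b^2$, and $F\le CA^2$ follows.
\end{proof}

\end{document}
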